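\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\tv}{d_{\mathrm{TV}}}
\newcommand{\eps}{\epsilon}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\NP}{\mathsf{NP}}
\newcommand{\RP}{\mathsf{RP}}
\newcommand{\RSUB}{\mathsf{RSUBEXP}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{defi}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{exm}[theorem]{Example}
\newtheorem{alg}[theorem]{Algorithm}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Hardness of Proper Learning]
{Spherical Gaussian Mixtures and the Hardness of Their Proper Learning}
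\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A Gaussian mixture is a convex combination of normal distributions.
The proper learning problem asks, given samples from such a mixture, for another
one that is close to it in total variation. For $k$ components in $\R^d$ with identity
covariance and bounded centers, polynomially many samples are enough, and a
close distribution of some other form can be found in polynomial time.
We prove that proper learning to accuracy $\eps$ is impossible in time
$\poly(k,d,1/\eps)$, unless $\NP=\RP$. This holds for noiseless samples from a true mixture,
and even if the output may have any number of components.
Under the randomized exponential time hypothesis, time $(kd/\eps)^{o(\log k/\log\log k)}$
is also impossible. The proof has three stages:
i) Encode an $\NP$-complete problem in the generating polynomials of a low rank moment tensor.
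ii) Simulate samples from the corresponding mixture without knowing its centers.
iii) Show that every accurate output has a center that is nearly a common zero of these polynomials.
The same conclusions hold for mixtures of linear regressions.
\end{abstract}

\maketitle

\section{Introduction}

Let $k,d$ be positive integers. A probability measure $\Gamma$ on $\R^d$ is called
$k$-atomic if it is supported on at most $k$ points. If $\Gamma$ gives the weights
$\lambda_1,\ldots,\lambda_k$ to the points $\mu_1,\ldots,\mu_k$, its Gaussian mixture is
\begin{equation}\label{eq:mix}
P_\Gamma := \lambda_1\cN(\mu_1,I_d)+\cdots+\lambda_k\cN(\mu_k,I_d).
\end{equation}
The points $\mu_i$ are called the centers. The moments of $\Gamma$ up to degree $\ell$
are the entries of the symmetric tensor
\begin{equation}\label{eq:tensor}
\cF_\ell(\Gamma) := \lambda_1(1,\mu_1)^{\otimes\ell}+\cdots+\lambda_k(1,\mu_k)^{\otimes\ell},
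\end{equation}
whose rank is at most $k$. Samples from $P_\Gamma$ give estimates of $\cF_\ell(\Gamma)$.
Fitting a mixture to samples is therefore closely related to approximating
a nearly low rank tensor by a low rank one.

\subsection{Proper learning}

In density estimation, we are given independent samples from an unknown $P_\Gamma$ and a
number $\eps>0$. We want a distribution $Q$ whose total variation distance from
$P_\Gamma$ is at most $\eps$. Nothing is assumed about the distances between the centers.
A method is called {\it proper} if $Q$ is again of the form \eqref{eq:mix}.
This is the form of output that maximum likelihood and the EM algorithm aim at.

When computing time is unlimited, $\poly(k,d,1/\eps)$ samples suffice for proper learning
(cf.~\cite{ABH20,SOAJ14}). For each fixed $k$ there are polynomial time proper methods
\cite{DWYZ23,FOS06,SOAJ14}, but their running times are at least exponential in $k$.
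For $d=1$ and bounded centers, Gaussian quadrature removes this dependence \cite{WY20}.
In high dimension, Diakonikolas and Kane \cite{DK20} used nearly vanishing polynomials
to obtain the running time
\begin{equation}\label{eq:DK}
\poly(dk/\eps)+(k/\eps)^{O(\log^2k)}.
\end{equation}
Their output is a mixture with identity covariance and more than $k$ components.
Later, building on work of Liu and Li \cite{LL22}, they reached the time
$\poly(k,d,1/\eps)$ for centers in a ball of radius $O(\sqrt{\log k})$ \cite{DK24}.
The output of that algorithm is not a Gaussian mixture. Mixtures of linear
regressions have a similar history \cite{CLS20,DK20,DK24}.
These works leave a basic question open: can proper learning be done in polynomial time?

The known lower bounds do not answer it. Maximum likelihood estimation is $\NP$-hard
for spherical mixtures \cite{TD18}, but the hard data sets are not drawn from a mixture.
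Recovering poorly separated centers needs superpolynomially many samples \cite{RV17},
but a proper learner need not recover the true centers. The statistical query and
cryptographic bounds of \cite{BRST21,DKS17,GVV22} use covariances that are far from
spherical. They also apply to improper learners, so by \cite{DK24} they cannot
extend to \eqref{eq:mix} with bounded centers. We know of no earlier superpolynomial
lower bound for density estimation of \eqref{eq:mix}, proper or not.

\subsection{Contributions}

We answer the question in the negative. Our main conclusions, stated precisely in
Corollary~\ref{cor:main}, concern mixtures whose centers lie in the unit ball.
\begin{itemize}
\item Unless $\NP=\RP$, no proper learner runs in time $\poly(k,d,1/\eps)$.
\item Unless $\NP$ has randomized subexponential time algorithms, no proper learner
runs in time $(kd/\eps)^{o(\log k/\log\log k)}$.
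\item Both bounds remain true if the output may have any number of components with
identity covariance. They also remain true if it may have $k^{O(1)}$ spherical
components with arbitrary variances.
\end{itemize}
Together with \cite{DK24}, the first item separates proper from improper learning.
Together with \eqref{eq:DK}, the other two show that, under the stated assumption,
fitting a mixture with identity covariance to accuracy $1/k$ takes quasi-polynomial
time and no less. We prove the first two bounds for mixtures of linear regressions as well.

Our reduction resembles Nie's method for low rank tensor approximation
\cite{Nie14,Nie17}. A low rank tensor satisfies linear relations, which are expressed by
generating polynomials. A nearby tensor almost satisfies them, and the points of a
good decomposition are almost common zeros. Nie computes the polynomials and then
solves them to get a decomposition. We go in the opposite direction. We prescribe
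generating polynomials that are hard to solve, and let the learner's decomposition solve them.

The difficulty is that the reduction must produce samples from a mixture whose centers
it cannot find. We overcome it with ideas from cryptography. The encoding in
\S\ref{ssc:hide} is a simple case of the zero knowledge proofs of Ishai, Kushilevitz,
Ostrovsky and Sahai \cite{IKOS07}; see also \cite{Cha88,ISW03}. The simulation of noise
by erasures in \S\ref{ssc:erase} was used for side channels by Duc, Dziembowski and Faust
\cite{DDF14}. The closest hardness result that we know is due to Ullman and Vadhan
\cite{UV11}. They show, under a cryptographic assumption, that private synthetic data
preserving low order marginals are hard to generate. Separations between proper and
improper learning of Boolean functions go back to Pitt and Valiant \cite{PV88}.

Our bounds need $\eps$ to tend to zero as $k$ grows, although $\eps=(\log k)^{-\omega(1)}$
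is small enough to rule out polynomial time under the stronger assumption.
They do not cover constant $\eps$, outputs with nonspherical covariances,
or the univariate problem with unequal variances studied in \cite{LS17}.

Section~\ref{sc:pre} fixes the model of computation and gives two elementary facts.
Section~\ref{sc:gp} studies generating polynomials for mixtures and constructs the hard ones.
The reduction for Gaussian mixtures is described and analyzed in \S\ref{sc:gauss},
and the one for linear regressions in \S\ref{sc:reg}.

\section{Preliminaries}\label{sc:pre}

\noindent{\bf Notation}\,
We write $[m]:=\{1,\ldots,m\}$ and $\ii:=\sqrt{-1}$, and $\log$ has base $2$.
For a vector $z$ and a set $S$ of indices, $z_S$ is the subvector indexed by $S$.
The Euclidean norm is $\|\cdot\|$. For a polynomial $p$, the sum of the absolute values
of its coefficients is $\|p\|_1$. The total variation distance is
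$\tv(P,Q):=\sup_A|P(A)-Q(A)|$. Every bounded complex function $\Psi$ satisfies
\begin{equation}\label{eq:tv}
|\E_P\Psi-\E_Q\Psi|\le 2\,\tv(P,Q)\,\sup|\Psi|.
\end{equation}
For a measure $\Gamma$ on $\R^m$ and $\rho>0$, we denote by $\rho\Gamma$ the law of
$\rho z$ with $z\sim\Gamma$. When $d\ge m$, we regard $\R^m$ as the span of the first $m$
coordinates of $\R^d$.

\subsection{Learners}\label{ssc:learn}

\begin{defi}\label{df:learner}
A learner with accuracy $\eps$ is a randomized algorithm with the following property.
It receives $k$, $d$ and independent samples from $P_\Gamma$, where $\Gamma$ is any
$k$-atomic measure on the unit ball of $\R^d$. It outputs the parameters of a mixture
\begin{equation}\label{eq:Q}
Q=\sum_{j=1}^Jq_j\,\cN(\nu_j,\sigma_j^2I_d),\qquad q_j\ge0,\quad \sum_{j=1}^Jq_j=1,
\end{equation}
such that $\tv(Q,P_\Gamma)\le\eps$ with probability at least $2/3$.
The learner is of type (a) if always $\sigma_1=\cdots=\sigma_J=1$.
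It is of type (b) if always $J\le k^\kappa$, for a fixed positive integer $\kappa$.
\end{defi}

A proper learner is of both types. The output centers $\nu_j$ may be anywhere in $\R^d$.

Algorithms are Turing machines, and they output rational numbers. In $T$ steps a learner
reads at most $T$ samples, each to at most $T$ binary digits. Our reductions build their
samples by elementary operations from coins and from univariate laws with explicit
distribution functions. These functions are combinations of the normal distribution function,
so they can be evaluated to $p$ digits in time $\poly(p)$. The digits that the learner reads
can thus be generated in polynomial time, with total variation error at most $1/100$.
We describe the reductions with exact real numbers and account for this error at the end.

\subsection{Quadratic systems}

A {\it quadratic system of size $s$} is an equation
\begin{equation}\label{eq:quad}
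B(w,w)=f,\qquad w\in\F_2^s,
\end{equation}
where the bilinear map $B:\F_2^s\times\F_2^s\to\F_2^s$ and the vector $f\in\F_2^s$ are given.
Since $w_a^2=w_a$, every system of equations of degree at most two over $\F_2$
takes this form after padding. Deciding whether \eqref{eq:quad} is solvable is
$\NP$-complete (cf.~\cite{GJ79}).

Let $\RSUB$ be the class of languages that, for every $\delta>0$, can be decided by a
randomized algorithm with one-sided error in time $O(2^{n^\delta})$ on inputs of length $n$.
The inclusion $\NP\subseteq\RSUB$ would contradict the randomized form of the
exponential time hypothesis \cite{IP01}.

\subsection{Marginals and erasures}\label{ssc:erase}

Two probability measures on $\{0,1\}^m$ are said to {\it agree below order $r$}
if they give $z_S$ the same law for every $S\subseteq[m]$ with $|S|<r$.

\begin{lem}\label{lem:cara}
Let $m\ge2$ and let $\Gamma_0$ be a probability measure on $\{0,1\}^m$.
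Some $m^r$-atomic measure $\Gamma$ on the support of $\Gamma_0$
agrees with $\Gamma_0$ below order $r$.
\end{lem}
\begin{proof}
Let $\pi(z)$ be the vector of the products $\prod_{a\in S}z_a$ with $0<|S|<r$.
It has at most $m+\cdots+m^{r-1}\le m^r-1$ entries. By Carath\'eodory's theorem,
$\E_{\Gamma_0}\pi(z)$ is a convex combination of at most $m^r$ vectors $\pi(z)$ with
$z$ in the support of $\Gamma_0$. Let $\Gamma$ be the corresponding measure.
Every function of $z_S$ is a multilinear polynomial in $z_S$, so for $|S|<r$
it has the same mean under both measures.
\end{proof}

For $0<\rho\le1$, let $p_0,p_1$ be the densities of $\cN(0,1)$ and $\cN(\rho,1)$.
Their total variation distance $\theta$ satisfies $0<\theta\le\rho/\sqrt{2\pi}<\rho$.
Let $\Xi_*,\Xi_0,\Xi_1$ be the laws with the densities
\[
\frac{\min(p_0,p_1)}{1-\theta},\qquad
\frac{p_0-\min(p_0,p_1)}{\theta},\qquad
\frac{p_1-\min(p_0,p_1)}{\theta}.
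\]
Then
\begin{equation}\label{eq:erase}
\cN(\rho b,1)=(1-\theta)\,\Xi_*+\theta\,\Xi_b\qquad(b=0,1).
\end{equation}
In other words, a noisy observation of the bit $b$ can be generated by a procedure
that looks at $b$ only with probability $\theta$.

\section{Generating polynomials for mixtures}\label{sc:gp}

We first show that an accurate mixture inherits the generating polynomials of the true one.
We then construct generating polynomials whose zeros are hard to find.

\subsection{Definition and approximate zeros}

Let $\Gamma$ be a finitely supported probability measure on $\R^m$. Its tensor
\eqref{eq:tensor} acts on polynomials of degree at most $\ell$ by
$\langle p,\cF_\ell(\Gamma)\rangle:=\E_\Gamma\,p$. Following \cite{Nie14,Nie17},
we call $p$ a {\it generating polynomial} for $\cF_\ell(\Gamma)$ if
\[
\langle p\cdot x^\alpha,\cF_\ell(\Gamma)\rangle=0\qquad(|\alpha|\le\ell-\deg p).
\]
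When $2\deg p\le\ell$, this implies $\E_\Gamma\,p^2=0$. So it holds exactly when $p$
vanishes on the support of $\Gamma$. We use $\ell=4$ and polynomials of the following kind.

\begin{defi}
A Boolean system in $m$ variables is a set $\Phi$ that consists of
$x_a^2-x_a$ for all $a\in[m]$, and of at most $2m$ polynomials of the forms
\[
x_c-x_ax_b,\qquad x_c-x_a-x_b+2x_ax_b,\qquad x_c,\qquad x_c-1.
\]
The set of its common zeros is denoted by $Z(\Phi)\subseteq\{0,1\}^m$.
\end{defi}

The first two forms describe multiplication and addition in $\F_2$.
The members of $\Phi$ are generating polynomials for $\cF_4(\Gamma)$ if and only if
$\Gamma$ is supported on $Z(\Phi)$. Put
\begin{equation}\label{eq:h}
h:=\sum_{\varphi\in\Phi}\varphi^2-\frac1{400}.
\end{equation}
Then $\deg h\le4$ and $\|h\|_1\le4m+2m\cdot25+1\le55m$. Also $h=-1/400$ on $Z(\Phi)$.

\begin{lem}\label{lem:round}
If $x\in\R^m$ and $h(x)<0$, then there is $z\in Z(\Phi)$ with
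$|x_a-z_a|\le1/10$ for all $a$.
\end{lem}
\begin{proof}
We have $|\varphi(x)|\le1/20$ for each $\varphi\in\Phi$. In the product
$|x_a|\,|x_a-1|\le1/20$, one factor is at least $1/2$, so the other is at most $1/10$.
Let $z$ be the point of $\{0,1\}^m$ nearest to $x$. Then
$|x_ax_b-z_az_b|\le0.11+0.1=0.21$. Hence each of the other polynomials $\varphi$ satisfies
\[
|\varphi(z)|\le|\varphi(x)|+3\cdot0.1+2\cdot0.21\le0.77.
\]
Since $\varphi(z)$ is an integer, it is zero.
\end{proof}

The centers of a competing mixture can be unbounded, and its variances can differ from one.
So we do not compare moments directly. We evaluate $h$ at the points
\begin{equation}\label{eq:xnu}
x(\nu):=\frac1{\sin\rho}\,(\sin\nu_1,\ldots,\sin\nu_m)\qquad(\nu\in\R^d),
\end{equation}
which turns it into a bounded function of $\nu$.
Note that $x(\rho z)=z$ for $z\in\{0,1\}^m$.

\begin{prop}\label{pr:zeros}
Let $\Phi$ be a Boolean system in $m\ge10$ variables, $\Gamma$ be a probability measure on
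$Z(\Phi)$, $0<\rho\le1/m$ and $d\ge m$. Let $Q$ be a mixture as in \eqref{eq:Q} with
$\tv(Q,P_{\rho\Gamma})\le\rho^{20}$. Assume that all $\sigma_j=1$, or that $J<d-m$.
Then $h(x(\nu_j))<0$ for some $j$.
\end{prop}
\begin{proof}
Expanding the sines gives a finite sum
\[
h(x(\nu))=\sum_\xi c_\xi\,e^{\ii\langle\xi,\nu\rangle},
\qquad \xi\in\mathbb{Z}^m,\quad\|\xi\|\le4.
\]
Since $\rho/2\le\sin\rho\le1$, the coefficients satisfy
\[
\sum_\xi|c_\xi|\le55m\,(2/\rho)^4\le880\rho^{-5}.
\]
We define a test function $\Psi$ on $\R^d$. If all $\sigma_j=1$, let
\[
\Psi(X):=\sum_\xi c_\xi\,e^{\|\xi\|^2/2-8}\,e^{\ii\langle\xi,X\rangle}.
\]
Otherwise $J<d-m$, so some unit vector $\omega$ is orthogonal to $\R^m$ and to all $\nu_j$.
In this case let
\[
\Psi(X):=\sum_\xi c_\xi\,e^{\ii\langle\tilde\xi,X\rangle},\qquad
\tilde\xi:=\xi+\sqrt{16-\|\xi\|^2}\;\omega .
\]
Here $\|\tilde\xi\|^2=16$, and $\langle\tilde\xi,\nu\rangle=\langle\xi,\nu\rangle$
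for every center $\nu$ of $Q$ or of $P_{\rho\Gamma}$.

In both cases $\sup|\Psi|\le880\rho^{-5}$. The characteristic function of
$\cN(\nu,\sigma^2I_d)$ is $e^{\ii\langle\xi,\nu\rangle-\sigma^2\|\xi\|^2/2}$.
So in both cases every component $\cN(\nu,\sigma^2I_d)$ of either mixture gives $\Psi$ the mean
$e^{-8\sigma^2}h(x(\nu))$. In particular, $\Psi$ has the mean $-e^{-8}/400$ under
$P_{\rho\Gamma}$. By \eqref{eq:tv},
\[
\sum_{j=1}^Jq_je^{-8\sigma_j^2}\,h(x(\nu_j))=\E_Q\Psi
\le-\frac{e^{-8}}{400}+1760\rho^{15}<0,
\]
where the last step uses $\rho\le1/10$. Hence one of the terms is negative.
\end{proof}

\subsection{Generating polynomials with hidden zeros}\label{ssc:hide}

To use Proposition~\ref{pr:zeros}, we need a measure on $Z(\Phi)$ whose low order
marginals can be sampled without knowing any point of $Z(\Phi)$.

\begin{exm}
Fix $b\in\F_2$, and let $z$ be uniform among the vectors in $\F_2^t$ whose entries sum to $b$.
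Any $t-1$ entries are independent and uniform, so they can be sampled without knowing $b$.
On the other hand, a relation that involves $b$ must involve all $t$ entries.
If we add the partial sums as new variables, the relation splits into quadratic ones,
but the last partial sum reveals $b$. The masks in the next construction prevent such leaks.
\end{exm}

\subsubsection{Construction}

Consider a quadratic system \eqref{eq:quad} of size $s\ge100$ and an integer $r$ with
$2\le r\le s$. Let $t:=2r$, and call the elements of $V:=[t]\times[t]$ {\it nodes}.
We introduce the unknowns
\begin{itemize}
\item $u_1,\ldots,u_t\in\F_2^s$, called the {\it shares};
\item $y_{vv'}=y_{v'v}\in\F_2^s$ for distinct nodes $v,v'$, called the {\it masks}.
\end{itemize}
For a node $v=(i,j)$, put $f_v:=f$ if $v=(1,1)$, and $f_v:=0$ otherwise.
The equation at $v$ is
\begin{equation}\label{eq:node}
B(u_i,u_j)+\sum_{v'\ne v}y_{vv'}=f_v.
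\end{equation}
The unknowns $u_i$, $u_j$ and $y_{vv'}$ $(v'\ne v)$ form the {\it view} of $v$.

Each of the $s$ coordinates of the left side of \eqref{eq:node} can be computed from the view
by at most $s^2$ multiplications and $s^2+t^2$ additions in $\F_2$.
Take one variable for each bit of a share or a mask, and one for the result of each operation.
The number of variables is at most
\[
ts+\tbinom{t^2}{2}s+t^2s\,(2s^2+t^2)\le2s^2+8s^5+24s^5\le s^6 .
\]
Add dummy variables so that there are exactly $m:=s^6$ of them.
Let $\Phi$ consist of all $x_a^2-x_a$, of the polynomial that describes each operation, and of
the polynomials $x_c$ or $x_c-1$ that equate the final results with the bits of $f_v$.
This is a Boolean system, and it can be written down in time $\poly(s)$.

\subsubsection{Properties}

For $z\in\{0,1\}^m$, let $w(z):=u_1+\cdots+u_t\in\F_2^s$ be the sum of the shares recorded in $z$.

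\begin{theorem}\label{th:hide}
There is a randomized procedure $\mathsf{Sim}$, running in time $\poly(s)$, that receives
$B,f,r$ and a set $S\subseteq[m]$ with $|S|<r$, and outputs a vector in $\{0,1\}^S$.
The system $\Phi$ and this procedure have the following properties.
\begin{itemize}
\item[i)] If $z\in Z(\Phi)$, then $w(z)$ solves \eqref{eq:quad}.
\item[ii)] If \eqref{eq:quad} is solvable, there is an $m^r$-atomic measure $\Gamma$ on
$Z(\Phi)$ such that, for every $S$ with $|S|<r$, the output of $\mathsf{Sim}$ has the law of
$z_S$ with $z\sim\Gamma$.
\end{itemize}
\end{theorem}
\begin{proof}
i) If $z\in Z(\Phi)$, then \eqref{eq:node} holds at every node. Add these equations.
Each mask occurs twice and cancels. By bilinearity, what remains is $B(w(z),w(z))=f$.

ii) Let $w$ solve \eqref{eq:quad}. For shares with sum $w$, define
\[
g_v:=B(u_i,u_j)+f_v\qquad(v=(i,j)\in V).
\]
Then $\sum_{v\in V}g_v=0$, and \eqref{eq:node} reads $\sum_{v'\ne v}y_{vv'}=g_v$.

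Let $W$ be a proper subset of $V$. Say that a mask $y_{vv'}$ {\it touches} $W$ if $v\in W$
or $v'\in W$. We claim that every choice of the masks touching $W$ that satisfies the equations
at the nodes of $W$ extends to a solution of all the equations. Indeed, the remaining equations are
\[
\sum_{v'\notin W,\ v'\ne v}y_{vv'}=g'_v:=g_v+\sum_{v'\in W}y_{vv'}\qquad(v\notin W).
\]
Adding the equations at the nodes of $W$ shows that the masks between $W$ and
$V\setminus W$ have the sum $\sum_{v\in W}g_v$. Therefore
$\sum_{v\notin W}g'_v=\sum_{v\in V}g_v=0$. Fix $v_0\notin W$. Set $y_{vv_0}:=g'_v$ for all
$v\notin W\cup\{v_0\}$, and set the other remaining masks to zero. This solves the remaining
equations and proves the claim. The case $W=\emptyset$ shows that solutions exist.

Define a measure $\Gamma_0$ on $Z(\Phi)$ as follows. Choose the shares uniformly subject to
$u_1+\cdots+u_t=w$. Then choose the masks uniformly among the solutions of all the equations
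\eqref{eq:node}. Finally, compute the results of the operations and set the dummy variables to zero.

Suppose $|W|<r$. The views of the nodes of $W$ contain at most $2|W|<t$ shares.
So these shares are independent and uniform. Given all the shares, the masks are uniform on an
affine space. By the claim, the projection to the masks touching $W$ maps this space onto
the solution set of the equations at $W$. An affine surjection preserves the uniform law,
and this solution set depends only on the shares seen by $W$.
Hence the views of $W$ can be sampled, jointly and exactly, in the following way.
\begin{itemize}
\item Choose the shares seen by $W$ independently and uniformly.
\item Fix $v_0\notin W$. Choose the masks touching $W$, other than $y_{vv_0}$ $(v\in W)$,
independently and uniformly.
\item For each $v\in W$, determine $y_{vv_0}$ from the equation at $v$.
\end{itemize}
These steps do not use $w$, and they can be carried out whether or not \eqref{eq:quad} is solvable.

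Under $\Gamma_0$, each of the $m$ variables is a known function of the view of a single node.
Given $S$, the procedure $\mathsf{Sim}$ picks such a node for each $a\in S$, samples the views
of these fewer than $r$ nodes, and computes $z_S$. Its output has the law of $z_S$ under $\Gamma_0$.
Lemma~\ref{lem:cara} now gives the required $\Gamma$.
\end{proof}

The tensor $\cF_4(\Gamma)$ in Theorem~\ref{th:hide} has the members of $\Phi$ as
generating polynomials. We never compute $\Gamma$. Only its existence is used.

\section{Hardness for Gaussian mixtures}\label{sc:gauss}

Let $\cL$ be a learner. We use it to solve a quadratic system in three stages:
\begin{itemize}
\item Build the generating polynomials $\Phi$.
\item Run $\cL$ on simulated samples from $P_{\rho\Gamma}$.
\item Round the output centers to common zeros of $\Phi$.
\end{itemize}

\subsection{An algorithm for quadratic systems}

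Let $s\ge100$, and let $C,r$ be integers with $1\le C\le s$ and $2\le r\le s$. Set
\begin{equation}\label{eq:par}
m:=s^6,\qquad k:=m^r,\qquad\rho:=m^{-(C+2)}.
\end{equation}
The learner will be allowed $k^C$ steps. Making $\rho$ small hides the centers from that
many samples. It also makes the required accuracy $\rho^{20}$ small, but this accuracy does not
depend on $r$. Increasing $r$ therefore makes it large in comparison with $1/k$.

\begin{alg}\label{alg:gauss}
Solving a quadratic system with a learner.\\
For a given system \eqref{eq:quad}, parameters \eqref{eq:par} and a dimension $d\ge m$, do the following.
\begin{itemize}
\item[Step 1] Construct $\Phi$ as in \S\ref{ssc:hide}.
\item[Step 2] Generate $k^C$ independent vectors $X\in\R^d$, each as follows.
Form $S\subseteq[m]$ by including each index independently with the probability $\theta$ of
\eqref{eq:erase}. If $|S|\ge r$, put $X:=0$. Otherwise obtain $z_S$ from a fresh run of
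$\mathsf{Sim}$, and draw independently
\[
X_a\sim\Xi_{z_a}\ \ (a\in S),\qquad X_a\sim\Xi_*\ \ (a\in[m]\setminus S),\qquad
X_a\sim\cN(0,1)\ \ (a>m).
\]
\item[Step 3] Run $\cL$ with the inputs $k,d$ on these vectors, for at most $k^C$ steps.
If it does not output a mixture, report failure. Otherwise let $\nu_1,\ldots,\nu_J$ be the centers.
\item[Step 4] For each $j$, compute the entries of $x(\nu_j)$ in \eqref{eq:xnu} to within $1/10$.
Round each entry to the nearer of $0$ and $1$, and call the result $z^{(j)}$.
\item[Step 5] If some $w(z^{(j)})$ solves \eqref{eq:quad}, output it. Otherwise report failure.
\end{itemize}
\end{alg}

Because of Step~5, the algorithm never outputs a wrong solution.
Its running time is polynomial in $k^C$ and $d$.

\subsection{Performance analysis}

We first check the samples.

\begin{lem}\label{lem:sim}
Suppose \eqref{eq:quad} is solvable, and let $\Gamma$ be as in Theorem~\ref{th:hide}.
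The law of one vector $X$ in Step~2 is within total variation distance $k^{-(C+1)}$ of $P_{\rho\Gamma}$.
\end{lem}
\begin{proof}
By \eqref{eq:erase}, an exact sample from $P_{\rho\Gamma}$ is obtained as follows. Draw $S$ as
in Step~2 and, independently, $z\sim\Gamma$. Then draw the coordinates $X_a$ by the displayed
rule of Step~2, whatever the size of $S$. Given $S$, this uses $z$ only through $z_S$.
By Theorem~\ref{th:hide}~ii), the two procedures have the same conditional law whenever $|S|<r$.
The remaining event has probability at most
\[
\tbinom mr\theta^r\le(m\rho)^r=m^{-(C+1)r}=k^{-(C+1)}.\qedhere
\]
\end{proof}

\begin{theorem}\label{th:gauss}
Let $m,k,\rho$ be as in \eqref{eq:par}. Assume that, for these $k$ and $d$,
\begin{itemize}
\item[i)] the learner $\cL$ has accuracy $\eps\le\rho^{20}$;
\item[ii)] it stops within $k^C$ steps;
\item[iii)] it is of type (a) and $d=m$, or it is of type (b) and $d=k^\kappa+m+1$.
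\end{itemize}
If \eqref{eq:quad} is solvable, then Algorithm~\ref{alg:gauss} outputs a solution
with probability at least $1/2$.
\end{theorem}
\begin{proof}
Let $\Gamma$ be as in Theorem~\ref{th:hide}. The measure $\rho\Gamma$ is $k$-atomic, and its
atoms have norm at most $\rho\sqrt m\le1$. So $P_{\rho\Gamma}$ is a valid input for $\cL$.
By Lemma~\ref{lem:sim}, the joint law of the $k^C$ simulated vectors is within $1/k$ of
that of independent samples from $P_{\rho\Gamma}$. Allow also for the rounding error in
\S\ref{ssc:learn}. By the conditions i) and ii), with probability at least
\[
\frac23-\frac1k-\frac1{100}\ge\frac12,
\]
Step~3 returns a mixture $Q$ with $\tv(Q,P_{\rho\Gamma})\le\rho^{20}$.

Suppose this happens. By the condition iii), either all $\sigma_j=1$ or $J<d-m$.
Proposition~\ref{pr:zeros} gives an index $j$ with $h(x(\nu_j))<0$.
By Lemma~\ref{lem:round}, $x(\nu_j)$ is within $1/10$ of a point $z\in Z(\Phi)$ in every
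coordinate. The approximation in Step~4 is then within $1/5$ of $z$, so $z^{(j)}=z$.
By Theorem~\ref{th:hide}~i), $w(z^{(j)})$ solves \eqref{eq:quad}.
\end{proof}

Choosing $C$ and $r$ in three ways gives the lower bounds.

\begin{cor}\label{cor:main}
Fix $0<\gamma\le1$. Consider learners of type (a), or of type (b) with a fixed $\kappa$.
\begin{itemize}
\item[i)] If a learner has accuracy $k^{-\gamma}$ and running time $\poly(k,d)$, then $\NP=\RP$.
\item[ii)] If a learner has accuracy $k^{-\gamma}$ and running time $(kd)^{o(\log k/\log\log k)}$,
then $\NP\subseteq\RSUB$.
\item[iii)] Suppose there is a constant $C_0$ such that, for every $c>0$, some learner has
accuracy $(\log k)^{-c}$ and running time $(kd)^{C_0}$ for all large $k$.
Then $\NP\subseteq\RSUB$.
\end{itemize}
In particular, unless $\NP=\RP$, mixtures of $k$ Gaussians with identity covariance
cannot be learned properly in time $\poly(k,d,1/\eps)$.
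\end{cor}
\begin{proof}
Choose $d$ as in the condition iii) of Theorem~\ref{th:gauss}, and put $\kappa:=0$ for type (a).
Then $kd\le k^{\kappa+2}$, and Algorithm~\ref{alg:gauss} runs in time $k^{O(C)}$.
We may assume that $s$ is large, since small systems can be solved by enumeration.
Note that
\begin{equation}\label{eq:r}
r=\lceil20(C+2)/\gamma\rceil\quad\Longrightarrow\quad k^{-\gamma}=m^{-r\gamma}\le\rho^{20}.
\end{equation}

i) Let the running time be at most $(kd)^{C_0}$, with $C_0$ an integer. Take
$C:=(\kappa+2)C_0$ and $r$ as in \eqref{eq:r}. Both are constants, and
Theorem~\ref{th:gauss} applies. The total time is $s^{O(Cr)}=\poly(s)$.
So an $\NP$-complete problem lies in $\RP$.

ii) Fix $0<\delta<1$. Take $C:=\lfloor s^{\delta/3}\rfloor$ and $r$ as in \eqref{eq:r}, so that
$r=O(C)$ and $r\le s$. We have $\log k=6r\log s$ and
$\log\log k\ge\log C\ge(\delta/4)\log s$. Hence
\[
\frac{\log k}{\log\log k}\le\frac{24r}{\delta}=O(C).
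\]
The learner thus takes $k^{o(C)}\le k^C$ steps, and Theorem~\ref{th:gauss} applies.
The total time is $2^{O(Cr\log s)}=O(2^{s^\delta})$. Every language in $\NP$ reduces to
quadratic systems of polynomial size, and $\delta$ is arbitrary. So $\NP\subseteq\RSUB$.

iii) Fix $0<\delta<1$. Take $C:=\lceil(\kappa+2)C_0\rceil$, $r:=\lfloor s^{\delta/2}\rfloor$ and
$c:=260(C+2)/\delta$. Then $\log k\ge r$ and $m\le r^{13/\delta}$, so
\[
(\log k)^{-c}\le r^{-c}\le m^{-20(C+2)}=\rho^{20}.
\]
Theorem~\ref{th:gauss} applies, and the total time is $2^{O(r\log s)}=O(2^{s^\delta})$.
We conclude as in ii).

The last assertion follows from i) with $\gamma=1$.
\end{proof}

\begin{remark}
For learners of type (a), the hard mixtures have small dimension. We have $d=k^{1/r}$ in the
item i), and $d=(\log k)^{O(1/\delta)}$ in the items ii) and iii). The algorithm behind
\eqref{eq:DK} is of type (a), so the exponent in ii) is optimal up to a power of $\log k$.
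That algorithm does not yield a quasi-polynomial algorithm for $\NP$. It uses more samples
than Lemma~\ref{lem:sim} allows us to simulate.
\end{remark}

\section{Hardness for mixtures of linear regressions}\label{sc:reg}

For a finitely supported probability measure $\Gamma$ on $\R^d$, let $R_\Gamma$ be the law of
the pair $(U,Y)\in\R^d\times\R$ with
\[
Y=\langle\beta,U\rangle+\zeta,\qquad
\beta\sim\Gamma,\quad U\sim\cN(0,I_d),\quad\zeta\sim\cN(0,1),
\]
where $\beta,U,\zeta$ are independent. A {\it regression learner} with accuracy $\eps$ receives
$k,d$ and samples from $R_\Gamma$, where $\Gamma$ is any $k$-atomic measure on the unit ball.
It outputs a measure $\widehat\Gamma$, with any finite number of atoms, such that
$\tv(R_{\widehat\Gamma},R_\Gamma)\le\eps$ with probability at least $2/3$.
Improper density estimation for this model is possible in polynomial time \cite{DK24}.

\subsection{An algorithm for quadratic systems}

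We keep the parameters \eqref{eq:par}, take $d:=m$, and put $\tau:=\rho/m$.
A sample from $P_{\rho\Gamma}$ will be converted into one from $R_{\tau\Gamma}$.

\begin{alg}\label{alg:reg}
Solving a quadratic system with a regression learner.
\begin{itemize}
\item[Step 1] Carry out Steps~1 and 2 of Algorithm~\ref{alg:gauss}.
\item[Step 2] For each vector $X$, draw fresh $U\sim\cN(0,I_m)$ and $\zeta\sim\cN(0,1)$.
If $\|U\|>m$, put $Y:=0$. Otherwise put
\[
Y:=\frac{\langle X,U\rangle}{m}+\Big(1-\frac{\|U\|^2}{m^2}\Big)^{1/2}\zeta .
\]
\item[Step 3] Run the learner on the pairs $(U,Y)$, for at most $k^C$ steps.
If it does not output a measure, report failure. Otherwise let $\beta_1,\ldots,\beta_J$ be the atoms.
\item[Step 4] Round each entry of each $\beta_j/\tau$ to the nearer of $0$ and $1$, and call the
resulting vectors $z^{(j)}$. Finish with Step~5 of Algorithm~\ref{alg:gauss}.
\end{itemize}
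\end{alg}

\subsection{Performance analysis}

The analysis follows that of Theorem~\ref{th:gauss}, with Hermite polynomials as test functions.

\begin{theorem}\label{th:reg}
Let $m,k,\rho$ be as in \eqref{eq:par} and $d=m$. Assume that
\begin{itemize}
\item[i)] the regression learner has accuracy $\eps\le\rho^{20}$;
\item[ii)] it stops within $k^C$ steps.
\end{itemize}
If \eqref{eq:quad} is solvable, then Algorithm~\ref{alg:reg} outputs a solution
with probability at least $1/2$.
\end{theorem}
\begin{proof}
Let $\Gamma$ be as in Theorem~\ref{th:hide}. Suppose first that $X\sim\cN(\rho z,I_m)$.
Given $U$ with $\|U\|\le m$, the variable $Y$ in Step~2 is normal with mean
$\langle\tau z,U\rangle$ and variance one. By Markov's inequality for $e^{\|U\|^2/4}$,
\[
\Pr(\|U\|>m)\le2^{m/2}e^{-m^2/4}\le2^{-m}\le k^{-(C+1)}.
\]
The last step holds because $(C+1)r\log m\le6s(s+1)\log s\le m$.
Together with Lemma~\ref{lem:sim}, this shows that each simulated pair is within
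$2k^{-(C+1)}$ of $R_{\tau\Gamma}$. The measure $\tau\Gamma$ is a valid input for the learner.
So, with probability at least $2/3-2/k-1/100\ge1/2$, the output $\widehat\Gamma$ satisfies
$\tv(R_{\widehat\Gamma},R_{\tau\Gamma})\le\rho^{20}$. Assume that it does.

Let $\Delta$ be the signed measure $\widehat\Gamma-\tau\Gamma$. Let $\eta(U)\in[0,1]$ be the total
variation distance between the conditional laws of $Y$ given $U$ in the two models.
The law of $U$ is the same in both, so $\E\,\eta(U)\le\rho^{20}$.
Applying \eqref{eq:tv} to the function $e^{\ii Y}$ gives
\[
|D(U)|\le2e^{1/2}\eta(U),\qquad\text{where}\quad
D(U):=\int e^{\ii\langle\beta,U\rangle}\,d\Delta(\beta).
\]
Hence $\E|D(U)|^2\le4e\rho^{20}$. The monic Hermite polynomials $H_\alpha$ satisfy
\[
\E\,H_\alpha(U)^2=\alpha!,\qquad
\E\big[H_\alpha(U)e^{\ii\langle\beta,U\rangle}\big]=\ii^{|\alpha|}\beta^\alpha e^{-\|\beta\|^2/2}.
\]
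For $|\alpha|\le4$ we have $\alpha!\le24$, and the Cauchy--Schwarz inequality gives
\[
\Big|\int\beta^\alpha e^{-\|\beta\|^2/2}\,d\Delta(\beta)\Big|
=\big|\E[H_\alpha(U)D(U)]\big|\le\sqrt{96e}\;\rho^{10}\le17\rho^{10}.
\]
Now use the polynomial $h$ of \eqref{eq:h}. Since $m\le1/\rho$,
\[
\Big|\int h(\beta/\tau)\,e^{-\|\beta\|^2/2}\,d\Delta(\beta)\Big|
\le55m\,\tau^{-4}\cdot17\rho^{10}\le935\rho .
\]
On the support of $\tau\Gamma$ we have $h(\beta/\tau)=-1/400$ and $\|\beta\|\le1$. Therefore
\[
\int h(\beta/\tau)\,e^{-\|\beta\|^2/2}\,d\widehat\Gamma(\beta)
\le-\frac{e^{-1/2}}{400}+935\rho<0,
\]
because $\rho\le1/m\le10^{-12}$. So $h(\beta_j/\tau)<0$ for some $j$.
By Lemma~\ref{lem:round}, $z^{(j)}\in Z(\Phi)$.
By Theorem~\ref{th:hide}~i), $w(z^{(j)})$ solves \eqref{eq:quad}.
\end{proof}

The proof of Corollary~\ref{cor:main} for type (a) uses only the two conditions of
Theorem~\ref{th:reg} and the running time $k^{O(C)}$ of the reduction.
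So it gives the following.

\begin{cor}\label{cor:reg}
The items i)--iii) of Corollary~\ref{cor:main} hold for regression learners.
In particular, unless $\NP=\RP$, mixtures of $k$ linear regressions with standard
Gaussian covariates and unit noise cannot be learned properly in time $\poly(k,d,1/\eps)$.
\end{cor}

\end{document}
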